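# Cohomology of partially hyperbolic algebraic actions in all degrees below the rank, with logarithmic loss of regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Z. J. Wang solved twisted cohomological equations of degree one over partially hyperbolic algebraic actions, with a loss of $\sigma>1$ derivatives. We solve them in every degree below the hyperbolic rank, for every finite-dimensional twist and for data of any positive regularity. The loss is only a power of a logarithm. In particular, the intermediate-degree part of the conjecture of A. and S. Katok holds for Weyl chamber flows, twisted Weyl chamber flows, their restrictions, and nilmanifold automorphisms. We also show that one logarithm must be lost.

## 1. Introduction

### 1.1. Previous results

Katok and Spatzier [KS] proved that smooth 1-cocycles over standard higher-rank Anosov actions are cohomologous to constants. Wang [W1, Theorems 2.2, 2.3, 2.5] treated general partially hyperbolic elements of a semisimple group $S$ or of $S\ltimes V$, with twists of modulus one. Her estimate is
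$$\|f\|_{m-\sigma}\le C\|h\|_m,\qquad m\ge m_0>\sigma>1,$$
locally uniformly in the acting elements. Real twists for split flows are treated in [W2], with estimates losing two derivatives. The Ad-twisted equations needed for local rigidity are studied in [W3]. Gorodnik and Spatzier [GS] proved cocycle rigidity for nilmanifold automorphisms. All these results concern first cohomology.

A. and S. Katok [KK] conjectured that, for a standard partially hyperbolic action of rank $\ell$, smooth cocycles of degree $1\le n\le \ell-1$ are cohomologous to constants, and that closed orbits give all obstructions in degree $\ell$. They proved this for toral automorphisms.

Ramírez proved the intermediate-degree part for the Weyl chamber flows of $SL(2,\mathbb R)^\ell$ [R1] and of $\prod SO^\circ(N_i,1)$ [R2]. He used explicit descriptions of the unitary duals, and the estimates of [R1] lose a multiple of the regularity. To my knowledge, degrees $2\le n<\ell$ have remained open for all simple groups, for instance degree 2 for the diagonal action on $SL(4,\mathbb R)/\Gamma$.

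### 1.2. Setting

Let $G$ be a Lie group, possibly disconnected. Let $\pi$ be a strongly continuous isometric representation of $G$ on a complex Banach space $E$. Write $E_m$ for the space of $C^m$ vectors. Its norm $|v|_m$ is the sum of the norms of the derivatives of order at most $m$.

**Regularity.** Fix $q\in[1,\infty]$. For $s>0$, $\beta\ge0$ and an even integer $m>s$, put
$$K_m(t,v)=\inf_{w\in E_m}\big(\|v-w\|+t|w|_m\big),\qquad
\|v\|_{s,\beta}=\Big\|\big(2^{js}(1+j)^\beta K_m(2^{-jm},v)\big)_{j\ge0}\Big\|_{\ell^q}.$$
The resulting Banach space $E^{s,\beta}$ does not depend on $m$ (Lemma 2.1). We omit $\beta$ when it is zero. Note that $E^{s+\epsilon}\subset E^{s,\beta}$ for all $\epsilon>0$ and all $\beta$, and that $\bigcap_sE^s$ is the space of smooth vectors. There are two standard examples.

- If $\pi$ is unitary we take $q=2$. Then $E^s$ is the Sobolev space, and $\|v\|_{s,\beta}\asymp\|(1-\Delta)^{s/2}\log^\beta(2-\Delta)v\|$, where $\Delta$ is the sum of the squares of a basis of $\mathfrak g$.
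- For continuous functions on a compact quotient $G/\Gamma$ we take $q=\infty$. Then $E^s$ is the Hölder space $C^s$ for $s\notin\mathbb N$.

**Distributions.** We write convolution as a product. Let $\mathcal D$ be the space of continuous linear maps $C_c^\infty(G)\to E$, written $\phi\mapsto\phi u$, such that $(\mu\phi)u=\pi(\mu)(\phi u)$ for every compactly supported measure $\mu$. Convergence in $\mathcal D$ means convergence for each $\phi$.

The space $E$ embeds in $\mathcal D$ by $\phi v=\pi(\phi)v$. The algebra $\mathcal E'(G)$ of compactly supported distributions contains $G$ and $U(\mathfrak g)$. It acts continuously on $\mathcal D$ by $\phi(bu)=(\phi b)u$.

**Cohomology.** Let $A=\mathbb Z^{\ell_0}\times\mathbb R^{\ell-\ell_0}\subset\mathbb R^\ell$, with standard basis $e_k$. Let $|a|$ be the $\ell^1$ norm and $\langle a\rangle=1+|a|$. Let $\alpha:A\to G$ and $\psi:A\to GL(W)$ be continuous homomorphisms, with $W$ finite-dimensional. Put $\tau(a)=\pi(\alpha(a))\otimes\psi(a)$. Through $\tau$, the algebra $\mathcal E'(A)$ acts on $\mathcal D\otimes W$. Set
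$$D_k=\delta_{e_k}-\delta_0\quad(k\le\ell_0),\qquad D_k=\tfrac{d}{dt}\delta_{te_k}\big|_{t=0}\quad(k>\ell_0).$$
For $M\subset\mathcal D$, the cochains and the differential are
$$\mathcal C^n(M)=M\otimes W\otimes\Lambda^n\mathbb C^\ell,\qquad \mathbf d=\sum_kD_k\,e_k\wedge .$$
This is the usual complex of the action. In degree one, a closed cochain records a cocycle on the discrete and infinitesimal generators.

Every finite-dimensional representation of $A$ splits according to the moduli of its eigenvalues. Thus $\mathfrak g=\bigoplus\mathfrak g_i$ and $W=\bigoplus W_\lambda$, with linear *Lyapunov functionals* $\chi_i,\lambda$ on $\mathbb R^\ell$ and constants $\kappa,\nu\ge0$ such that
$$\|\operatorname{Ad}\alpha(a)|_{\mathfrak g_i}\|\le C\langle a\rangle^\kappa e^{\chi_i(a)},\qquad
\|\psi(a)|_{W_\lambda}\|\le C\langle a\rangle^\nu e^{\lambda(a)}.\tag{1}$$
When there are no Jordan blocks we take $\kappa=\nu=0$. Call $\psi$ *neutral* if all its eigenvalues have modulus one.

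Our only dynamical hypothesis is exponential mixing along a subgroup.

**(EM$_r$)** There are a discrete subgroup $A_0\cong\mathbb Z^r$ of $A$, with $r\ge1$, and constants $\gamma>0$, $m_0\in\mathbb N$, such that for every compact $\Omega\subset G$,
$$\|\pi(\phi)\pi(\alpha(a))v\|\le C_\Omega\, e^{-\gamma|a|}\|\phi\|_{C^{m_0}}|v|_{m_0}\qquad(a\in A_0,\ \operatorname{supp}\phi\subset\Omega).$$

For unitary $\pi$, this follows by duality from
$$|\langle\pi(\alpha(a))v,w\rangle|\le Ce^{-\gamma|a|}|v|_{m_0}|w|_{m_0}\qquad(a\in A_0).\tag{2}$$

### 1.3. New results

**Theorem A.** *Assume* (EM$_r$), *and let $\psi$ be arbitrary. There is a linear operator $H$ of degree $-1$, independent of $s$, such that for all $s>0$ and all cochains $\omega$ of degree $n$,*
$$\|H\omega\|_s\le C_s\|\omega\|_{s,\;n+\nu+\kappa s}.\tag{3}$$
*In particular $H$ maps $E^{s+\epsilon}$ to $E^s$ for every $\epsilon>0$, and preserves smoothness. For $\omega\in\mathcal C^n(E^s)$ the following hold.*

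1. *If $n<r$ and $\mathbf d\omega=0$, then $\omega=\mathbf dH\omega$.*
2. *Suppose $n<r-1$, or $n<r$ and $\psi$ is neutral. If $\mathbf d\omega\in\mathcal C^{n+1}(E^s)$, then $\omega=\mathbf dH\omega+H\mathbf d\omega$.*
3. *Suppose $n=r=\ell$ and $\psi$ is neutral. Then $\mathcal I(\omega)=\int_A\tau(a)\omega\,da$ converges in $\mathcal D$. If $\mathcal I(\omega)=0$, then $\omega=\mathbf dH\omega$. Conversely, $\mathcal I(\omega)=0$ if $\omega$ has a primitive of positive regularity.*

In the *algebraic setting*, $S$ is connected and semisimple, with finite centre and no compact factors. The group $G$ is $S$ or $S\ltimes V$, with $V$ a finite-dimensional real representation. The representation $\pi$ is unitary, and its restriction to each simple factor of $S$ is isolated from the trivial representation. The hypotheses of [W1] imply this condition [W1, Remark 3.7].

The *hyperbolic rank* of $\alpha$ is the dimension of the span of its Lyapunov functionals on $\mathfrak s=\mathfrak g/V$. One partially hyperbolic element gives hyperbolic rank 1. Two commuting elements with independent hyperbolic parts give hyperbolic rank 2.

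**Theorem B.** *In the algebraic setting, let $\alpha$ have hyperbolic rank $r\ge1$. Then* (EM$_r$) *holds.*

*Moreover, given $s,\epsilon>0$, there are a constant $C$ and a neighbourhood of $\alpha$ in $\operatorname{Hom}(A,G)$ with the following property. For each $\alpha'$ in it and each unitary character $\psi$, there is an operator $H$ satisfying conclusions 1–3 on $E^{s+\epsilon}$, with $\|H\omega\|_s\le C\|\omega\|_{s+\epsilon}$.*

The cases $A=\mathbb Z$ and $A=\mathbb Z^2$, with $n=1$, give Theorems 2.2 and 2.3 of [W1] **for every $\sigma>0$ and every real $m>\sigma$**, including their local uniformity.

**Corollary C.** *Consider one of the following actions on a space $X$.*

- *(a) An action by translations, of hyperbolic rank $r\ge1$, on $S/\Gamma$ or on $(S\ltimes\mathbb R^N)/(\Gamma\ltimes\mathbb Z^N)$. Here $\Gamma$ is an irreducible lattice, and no simple factor of $S$ fixes a nonzero vector of $\mathbb R^N$.*
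- *(b) The quotient of an action in (a) by a compact subgroup commuting with it.*
- *(c) A $\mathbb Z^\ell$-action by automorphisms of a compact nilmanifold, having a subgroup $\mathbb Z^r$ whose nonzero elements are ergodic.*

*Then the conclusions of Theorem A hold for functions of mean zero in the Sobolev scale, and also in the Hölder scale if $X$ is compact. In particular, for every twist $W$,*
$$H^n(A,C^\infty(X)\otimes W)=H^n(A,W)\qquad(n<r).$$
*For noncompact $X$, $C^\infty(X)$ means the smooth vectors of $L^2(X)$.*

With $W$ trivial and $r=\ell$, this is the intermediate-degree part of the Katok–Katok conjecture for these actions.

**Theorem D.** *In case (a), let $E=L^2_0(X)$, $A=\mathbb Z^\ell$ and $r=\ell$, and let $\psi$ be a unitary character. Let $1\le n\le\ell$, $s>0$ and $0\le\beta<1$. There is a closed $\omega\in\mathcal C^n(E^{s,\beta})$, with $\mathcal I(\omega)=0$ if $n=\ell$, that has no primitive in $E^s$.*

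Thus $\sigma=0$ is impossible in Wang's theorems. For the actions in Theorem D with no Jordan blocks, the optimal loss in degree one is exactly one logarithm.

I do not determine the best power of the logarithm in the other cases. I also do not address noninvertible actions or the closed-orbit part of the conjecture.

**Method.** We sum a cochain over cones in $A$. The sums are distributions, each regular in certain frequency directions. We glue them with a pseudodifferential partition of unity indexed by the Lyapunov spaces.

Summation along rays and the "higher-rank trick" come from [KS]. Mixing was used to control neutral derivatives in [GS] and [W1]. Our gluing is modelled on the Čech–de Rham collating formula [BT, §9]. Microlocal analysis of this complex for Anosov actions appears, for a different purpose, in [BGHW].

## 2. Convolution calculus

Fix a cutoff $\vartheta$ on $G$, equal to 1 near the identity and supported in an exponential chart. Let $\Psi^m$ consist of those $b\in\mathcal E'(G)$ that are smooth off the identity and for which the Fourier transform $\sigma_b$ of $\vartheta b$, in this chart, satisfies
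$$|\nabla^k\sigma_b(\xi)|\le C_k(1+|\xi|)^{m-k}\qquad(k\ge0).$$
A family is *bounded* in $\Psi^m$ if these constants are uniform and $(1-\vartheta)b$ is bounded in $C_c^\infty(G)$. Let $WF(b)\subset\mathfrak g^*\setminus0$ be the closed cone of directions near which $\sigma_b$ does not decay rapidly.

Convolution by $b$ is a properly supported pseudodifferential operator on $G$. The standard calculus [H, §18.1] gives the following facts.

- **(P1)** $\Psi^m\Psi^{m'}\subset\Psi^{m+m'}$, principal symbols multiply, and $WF(bb')\subset WF(b)\cap WF(b')$.
- **(P2)** If $b\in\Psi^m$, $g\in G$ and $Y\in\mathfrak g$, then $gbg^{-1}$ and $[Y,b]$ lie in $\Psi^m$. Also $WF(gbg^{-1})=\operatorname{Ad}^*(g)WF(b)$ and $WF([Y,b])\subset WF(b)$.
- **(P3)** Let $b\in\Psi^0$. Let $L\in U(\mathfrak g)$ have order $m$, with principal symbol nonvanishing on $WF(b)$. Then $b=b'L+b''$ with $b',b''\in\Psi^{-m}$.

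To obtain (P3), divide the symbol of $b$ by the principal symbol of $L$ near $WF(b)$. The error has order $-1$ and wave front set contained in $WF(b)$. Repeat this $m$ times.

These operations are uniform on bounded families, including the rapid decay outside fixed closed cones. They are locally uniform in $g$, in $Y$ and in the coefficients of $L$.

Call a sequence $(f_j)_{j\ge0}$ in $C_c^\infty(G)$ *dyadic* if $\{2^{jm}f_j\}$ is bounded in $\Psi^m$ for every real $m$. The functions $\sigma_{f_j}(2^j\,\cdot)$ are then bounded in the Schwartz space, so
$$\|f_j\|_{L^1}\le C,\qquad\|f_j\|_{C^k}\le C_k2^{j(k+\dim G)}.\tag{4}$$
By (P1), if $b\in\Psi^m$, then $(2^{-jm}f_jb)$ and $(2^{-jm}bf_j)$ are again dyadic.

Choose a Schwartz function $\zeta$ on $\mathfrak g$ whose Fourier transform has compact support and equals 1 near 0. In the exponential chart, put $S_j=\vartheta\,2^{j\dim G}\zeta(2^jY)\,dY$. This is an approximate identity. The sequence $\varphi_0=S_0$, $\varphi_j=S_j-S_{j-1}$ is dyadic.

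**Lemma 2.1.** *Let $m>s$ be even.*

*(a) If $(f_j)$ is dyadic, then $\|f_jv\|\le CK_m(2^{-jm},v)$.*

*(b) There are finitely many dyadic sequences $(f_j)$ such that, for all $u\in\mathcal D$,*
$$\|u\|_{s,\beta}\le C\max_{(f_j)}\big\|\big(2^{js}(1+j)^\beta\|f_ju\|\big)_j\big\|_{\ell^q}.$$
*In particular $u\in E^{s,\beta}$ if the right side is finite.*

*Proof.* (a) Apply (P3) to $b=1$ and $L=\Delta^{m/2}$. With (4), this gives $\|f_jw\|\le C2^{-jm}|w|_m$. Also $\|f_j(v-w)\|\le C\|v-w\|$. Take the infimum over $w$.

(b) Use the sequences $2^{-jh}Y_1\cdots Y_h\varphi_j$, where $h\le m$ and the $Y$'s run over a basis of $\mathfrak g$. Let $c_j$ be the sum of the corresponding norms $\|f_ju\|$. If the right side is finite, then $\sum\varphi_ju$ converges in $E$. Its sum is $u$, because $\phi S_j\to\phi$ in $C_c^\infty(G)$. Splitting the sum at $j$ gives
$$K_m(2^{-jm},u)\le\sum_{k\ge0}\min(1,2^{(k-j)m})\,c_k .$$
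Since $0<s<m$, Young's inequality proves (b). ∎

Together, (a) and (b) show that $E^{s,\beta}$ is independent of $m$. We will also use two immediate consequences of the definitions:
$$K_m(t,v)\le K_m(1,v)=\|v\|,\qquad K_m(t,v)\le Ct^{s/m}\|v\|_s\qquad(t>0).\tag{5}$$

## 3. The homotopy formula

We treat each $W_\lambda$ separately, so assume $W=W_\lambda$. Put
$$Q=\operatorname{span}_{\mathbb R}A_0,\qquad P=Q\cap\ker\lambda,\qquad p=\dim P.$$
Then $p\in\{r-1,r\}$, and $p=r$ if $\psi$ is neutral.

Bounded subsets of $A$ act uniformly boundedly on $E_{m_0}$. Hence the inequality in (EM$_r$) holds for all $a\in A$ within a fixed distance of $Q$. By (1) and (5), there is $c=c(s)>0$ with
$$\|\phi\,\tau(a)\omega\|\le C_\phi\, e^{-c|a|}\|\omega\|_s\tag{6}$$
for all $a\in A$ within a fixed distance of $Q\cap\{\lambda\le0\}$.

### 3.1. Choice of cones

**Lemma 3.1.** *If $p\ge1$, there are unit vectors $v_i\in P$, one for each Lyapunov space $\mathfrak g_i$, such that:*

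*(i) any $p$ or fewer of them, with distinct indices, are linearly independent;*

*(ii) for each nonempty set $I$ of indices, $\max_{i\in I}\chi_i\ge0$ on the cone $\Sigma_I=\sum_{i\in I}\mathbb R_{\ge0}v_i$.*

*Proof.* Fix an inner product on $P$, and first let $v_i$ be dual to $\chi_i|_P$.

If 0 lies in the convex hull of $\{\chi_i|_P:i\in I\}$, then $\max_{i\in I}\chi_i\ge0$ on all of $P$. So (ii) holds for this $I$ with any choice of vectors.

Otherwise, every convex combination $v=\sum_{i\in I}t_iv_i$ satisfies
$$\max_{i\in I}\chi_i(v)\ge\sum_{i\in I} t_i\chi_i(v)=(v,v)>0.$$
By compactness of the simplex, this positivity survives small perturbations of the $v_i$. Perturb them to satisfy (i), and normalize. ∎

### 3.2. Summation over cones

All brackets below are graded commutators. Let $\iota_k$ be the contraction dual to $e_k$, so that $[\mathbf d,\iota_k]=D_k$. Put $\mu_k=\delta_0$ for $k\le\ell_0$, and $\mu_k=\int_0^1\delta_{te_k}dt$ otherwise. Then $\mu_kD_k=\delta_{e_k}-\delta_0$.

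To the edge from $x$ to $x+e_k$ in $\mathbb Z^\ell$, assign the operator $-\delta_x\mu_k\iota_k$. To the reversed edge, assign its negative. The operator $h$ of an edge from $x$ to $y$ then satisfies $[\mathbf d,h]=\delta_x-\delta_y$. Any two edge operators anticommute.

For each $i$, choose a lattice path $x_i(t)$, $t=0,1,\dots$, with $x_i(0)=0$ and $x_i(t)=tv_i+O(1)$. Let $h_i(t)$ be the operator of its $t$-th edge. Then
$$T_i^R=\sum_{t<R}h_i(t)\qquad\text{satisfies}\qquad[\mathbf d,T_i^R]=1-\delta_{x_i(R)}.\tag{7}$$

For a tuple $I=(i_1,\dots,i_n)$ of length $|I|=n\le p$, define
$$T_I=\lim_{R\to\infty}T^R_{i_n}\cdots T^R_{i_1},\qquad T_\emptyset=1.$$
(If $p=0$, only $T_\emptyset$ is needed.) The product is alternating in $I$, so it vanishes if an index is repeated.

For distinct indices, $T_I$ is a sum, over $t\in\mathbb Z_{\ge0}^n$, of matrix-valued measures of bounded mass. The $t$-th measure is supported within bounded distance of $\sum t_kv_{i_k}$. By Lemma 3.1(i), this vector has length comparable to $|t|$. Thus $T_I$ is a locally finite measure on $A$. By (6), $T_I\omega$ converges in $\mathcal D$ for every $\omega$ of positive regularity. The operator $T_I$ lowers degree by $n$.

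For $1\le n\le p+1$, put
$$Z_I=\sum_{k=1}^n(-1)^{n-k}\,T_{I\setminus k},$$
where $I\setminus k$ is $I$ with its $k$-th entry deleted. We claim that
$$[\mathbf d,T_I]=Z_I\quad(1\le |I|\le p),\qquad[\mathbf d,Z_I]=0\quad(1\le |I|\le p+1).\tag{8}$$
These identities hold as distributions on $A$. They also hold when applied to any $\omega$ such that $\omega$ and $\mathbf d\omega$ have positive regularity.

If an index is repeated, all the expressions in (8) vanish by alternation. Otherwise, apply (7) and the Leibniz rule to the truncated product. The error terms contain a factor $\delta_{x_i(R)}$. They have mass $O(R^{n-1})$ and are supported near $P$, at distance at least $cR-O(1)$ from the origin. They therefore tend to zero in both senses, by (6). This proves the first identity. The second follows from the first, because each double deletion occurs twice with opposite signs.

### 3.3. Gluing

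The open cones
$$U_i=\{\xi\in\mathfrak g^*:\xi|_{\mathfrak g_i}\ne0\}$$
cover $\mathfrak g^*\setminus0$ and are invariant under $\operatorname{Ad}^*\alpha(A)$. A subordinate partition of unity by symbols of order zero gives
$$\rho_i\in\Psi^0,\qquad WF(\rho_i)\subset U_i,\qquad\sum_i\rho_i=1.$$
Put $\theta_i=[\mathbf d,\rho_i]$. Then $\sum_i\theta_i=0$ and $[\mathbf d,\theta_i]=0$. Define
$$B_I=\rho_{i_1}\theta_{i_2}\cdots\theta_{i_n},\qquad H_n=\sum_{|I|=n}B_IT_I,\qquad H=\sum_{n=1}^p(-1)^{n-1}H_n.$$
The sums run over all ordered tuples. For now $H$ takes values in distributions; Section 4 proves its regularity.

**Lemma 3.2.** *If $\omega$ and $\mathbf d\omega$ have positive regularity, then*
$$\omega=\mathbf dH\omega+H\mathbf d\omega+\sum_{|I|=p+1}B_IZ_I\omega.\tag{9}$$

*Proof.* Put $F_n=\sum_{|I|=n}\theta_{i_1}\cdots\theta_{i_n}T_I$ and $F_0=1$.

In $\sum_{|I|=n}B_IT_{I\setminus k}$, sum first over $i_k$. The result is zero for $k\ge2$, and is $F_{n-1}$ for $k=1$. Hence
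$$\sum_{|I|=n}B_IZ_I=(-1)^{n-1}F_{n-1}\qquad(1\le n\le p+1).$$
The operator $B_I$ has degree $n-1$, and $[\mathbf d,B_I]=\theta_{i_1}\cdots\theta_{i_n}$. So (8) gives
$$[\mathbf d,H_n]=F_n+(-1)^{n-1}\sum_{|I|=n}B_IZ_I=F_n+F_{n-1}.$$
The alternating sum telescopes to $[\mathbf d,H]=1-(-1)^pF_p$, which is (9). ∎

### 3.4. Conclusions 1–3 of Theorem A

Let $|I|=p+1$. Since $Z_I$ lowers degree by $p$, the last term of (9) vanishes when $\deg\omega<p$. This proves conclusion 2. It also proves conclusion 1, except when $\deg\omega=p=r-1$.

In that remaining case, choose a unit vector $v_*\in Q$ with $\lambda(v_*)<0$, and a corresponding lattice path $x_*$. For closed $\omega$, formula (7) gives
$$\omega-\tau(x_*(R))\omega=\mathbf dT_*^R\omega .$$
The cochain $T_*^R\omega$ has degree $p-1$, so $Z_I$ annihilates it. By (8), $Z_I$ also annihilates its differential. Therefore
$$Z_I\omega=Z_I\,\tau(x_*(R))\omega\qquad\text{for all }R.$$
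Since $v_*\notin P$, we have $|Rv_*+v|\ge c(R+|v|)$ for $v\in P$. By (6), the right side tends to zero in $\mathcal D$. Hence $Z_I\omega=0$, which completes conclusion 1.

For conclusion 3, we have $p=\ell$, and $\mathcal I(\omega)$ converges by (6). For degree reasons, $Z_I=\mu\,\iota_1\cdots\iota_\ell$ with $\mu$ a locally finite scalar measure on $A$. The identity $[\mathbf d,Z_I]=0$ says that $D_k\mu=0$ for every $k$. So $\mu$ is translation invariant, and is thus a multiple of Haar measure. If $\mathcal I(\omega)=0$, it follows that $Z_I\omega=0$, and (9) gives $\omega=\mathbf dH\omega$.

Conversely, suppose $\omega=\sum_k D_k\eta_k$ with each $\eta_k$ of positive regularity. By Fubini's theorem, $\mathcal I(fv)=(\int f)\,\mathcal I(v)$ for $f\in C_c^\infty(A)$ and $v$ of positive regularity. Take $\int f=1$. Since $\int D_kf=0$,
$$\mathcal I(\omega)=\mathcal I(f\omega)=\sum_k\mathcal I\big((D_kf)\eta_k\big)=0.$$

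## 4. The regularity estimate

It remains to prove (3).

**Lemma 4.1.** *Each matrix entry of $B_I$ is a finite sum of terms $b\,\alpha(a')$, where $a'\in\mathbb Z^\ell$, $b\in\Psi^0$ and $WF(b)\subset\bigcap_{i\in I}U_i$.*

*Proof.* For $k\le\ell_0$ and $g=\alpha(e_k)$,
$$[D_k,\rho_i]=(g\rho_ig^{-1}-\rho_i)\,g\otimes\psi(e_k).$$
For $k>\ell_0$ we have $[D_k,\rho_i]=[d\alpha(e_k),\rho_i]\otimes1$. In the product defining $B_I$, move all group elements to the right. Now use (P1), (P2) and the invariance of the $U_i$. ∎

**Lemma 4.2.** *Let $b\in\Psi^0$ with $WF(b)\subset\bigcap_{i\in I}U_i$. Let $(f_j)$ be dyadic, let $m\ge m_0$ be even, and put $M=m_0+\dim G$. For $a\in A$ within a fixed distance of $\Sigma_I$,*
$$\|f_jb\,\pi(\alpha(a))v\|\le C\,K_m\Big(\min\big\{(2^{-j}\langle a\rangle^\kappa)^m,\ 2^{jM}e^{-\gamma|a|}\big\},\,v\Big).$$

*Proof.* The sequence $(f_jb)$ is dyadic. By (4), the operators $f_jb\,\pi(\alpha(a))$ are uniformly bounded on $E$. It therefore suffices to bound their norms from $E_m$ to $E$ by a constant times each entry of the minimum.

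The second bound follows from (EM$_r$) and (4).

For the first, Lemma 3.1(ii) provides $i\in I$ with $\chi_i(a)\ge-C$. Let $L_i=(\sum Y^2)^{m/2}$, where $Y$ runs over a basis of $\mathfrak g_i$. Its principal symbol is nonzero on $U_i$. By (P3), $b=b_i'L_i+b_i''$ with $b_i',b_i''\in\Psi^{-m}$. By (4),
$$\|f_jb\,\pi(\alpha(a))w\|\le C2^{-jm}\big(\|L_i\pi(\alpha(a))w\|+\|w\|\big).$$
Since $Y\pi(g)=\pi(g)\operatorname{Ad}(g^{-1})Y$, inequality (1) gives
$$\|L_i\pi(\alpha(a))w\|\le C\big(\langle a\rangle^\kappa e^{-\chi_i(a)}\big)^m|w|_m\le C\langle a\rangle^{\kappa m}|w|_m .\qquad∎$$

*Proof of (3).* Let $\omega$ have degree $n$. Only tuples with $|I|\le n$ and distinct entries contribute to $H\omega$. Fix such a tuple, a dyadic sequence $(f_j)$, and an even $m>\max(s,m_0)$.

On the support of the $t$-th term of $T_I$ we have $\lambda(a)=O(1)$, and hence $\|\psi(a)\|\le C\langle t\rangle^\nu$. Lemmas 4.1 and 4.2 give, for some $c>0$,
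$$\|f_jB_IT_I\omega\|\le C\sum_{t\in\mathbb Z_{\ge0}^{|I|}}\langle t\rangle^\nu K_m\Big(\min\big\{(2^{-j}\langle t\rangle^\kappa)^m,\ 2^{jM}e^{-c|t|}\big\},\,\omega\Big).\tag{10}$$
Split this sum at $|t|=C_1(1+j)$.

If $C_1$ is large enough, then by (5) the tail is at most
$$C\|\omega\|_s\sum_{|t|>C_1(1+j)}\langle t\rangle^\nu\big(2^{jM}e^{-c|t|}\big)^{s/m}\le C2^{-j(s+1)}\|\omega\|_s.\tag{11}$$

The remaining $O((1+j)^n)$ terms contribute at most
$$C(1+j)^{n+\nu}K_m(2^{-j'm},\omega),\qquad j'=\max\big(0,\lfloor j-\kappa\log_2(1+j)\rfloor\big).$$
The map $j\mapsto j'$ has fibres of bounded size, and
$$2^{js}(1+j)^{n+\nu}\le C\,2^{j's}(1+j')^{n+\nu+\kappa s}.$$
Multiply (10) by $2^{js}$, take the $\ell^q$ norm, and apply Lemma 2.1(b). This proves (3) and completes the proof of Theorem A. ∎

## 5. Algebraic actions

We use the following known decay of matrix coefficients ([KS], [KM]; see [W1, Theorem 3.6]). In the algebraic setting there are $\gamma_0>0$ and $m_0$ such that
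$$|\langle\pi(g)v,w\rangle|\le C\|\operatorname{Ad}_{\mathfrak s}g\|^{-\gamma_0}|v|_{m_0}|w|_{m_0}\qquad(g\in S).\tag{12}$$
Homomorphisms of $A$ are close when their discrete and infinitesimal generators are close.

**Lemma 5.1.** *Let $\varrho$ be a finite-dimensional representation of $A$ with Lyapunov splitting $\bigoplus F_\chi$. Every nearby representation $\varrho'$ has an invariant splitting $\bigoplus F'_\chi$, which tends to the original one as $\varrho'\to\varrho$. For each $\delta>0$, uniformly for $\varrho'$ in some neighbourhood of $\varrho$,*
$$\|\varrho'(a)|_{F'_\chi}\|\le C_\delta\, e^{\chi(a)+\delta|a|}\qquad(a\in A).$$

*Proof.* Choose $a_*\in\mathbb Z^\ell$ on which the functionals $\chi$ take distinct values. Let $F'_\chi$ be the spectral subspace of $\varrho'(a_*)$ for the eigenvalues of modulus near $e^{\chi(a_*)}$. It depends continuously on $\varrho'$, and it is invariant because $A$ is abelian.

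For a large integer $R$, the norms of $e^{-\chi(a)}\varrho(a)|_{F_\chi}$ at the points $a=\pm Re_k$ are less than $e^{\delta R}$. These finitely many inequalities persist under perturbation. Submultiplicativity gives the claim. ∎

### Proof of Theorem B

*Uniform mixing.* Choose $r$ of the vectors $e_k$ so that the Lyapunov functionals on $\mathfrak s$ have no common zero on their span $Q$ other than 0. Let $A_0$ be the group they generate. Since $\det\operatorname{Ad}_{\mathfrak s}=1$, we have $\max_\chi\chi(a)\ge c|a|$ on $Q$.

Write $\alpha'(a)=u(a)g(a)$ with $u(a)\in V$ and $g(a)\in S$, allowing $V=0$. Lemma 5.1, applied to $\mathfrak s$ and to $-a$, gives
$$\|\operatorname{Ad}_{\mathfrak s}g(a)\|\ge C_\delta^{-1}e^{(c-\delta)|a|}\qquad(a\in A_0).$$

Apply the lemma also to $V$. Write $V=V_0'\oplus V_1'$, where $V_0'$ corresponds to the zero functional and $V_1'$ to all the others. Split $u=u_0+u_1$ accordingly.

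Choose $a_*$ on which no nonzero functional of $V$ vanishes. Then $1-g(a_*)$ has a uniformly bounded inverse on $V_1'$. Commutativity gives
$$(1-g(a_*))u_1(a)=(1-g(a))u_1(a_*).$$
Hence $u_1(a)=z-g(a)z$, where $z=(1-g(a_*))^{-1}u_1(a_*)$ is uniformly bounded. The relation $u_0(a+a')=u_0(a)+g(a)u_0(a')$ gives $|u_0(a)|\le C_\delta e^{2\delta|a|}$.

In $G$ we now have
$$\alpha'(a)=(z+u_0(a))\cdot g(a)\cdot(-z).$$
For $u\in V$ we have $\|\operatorname{Ad}u\|\le C(1+|u|)$. So (12) gives
$$|\langle\pi(\alpha'(a))v,w\rangle|\le C_\delta\, e^{-(\gamma_0(c-\delta)-2\delta m_0)|a|}\,|v|_{m_0}|w|_{m_0}\qquad(a\in A_0).$$
Fixing a small $\delta$ proves (2), and hence (EM$_r$), uniformly near $\alpha$.

*The uniform estimate.* Construct $H$ for $\alpha'$ using the vectors $v_i$, the paths and the $\rho_i$ chosen for $\alpha$. The identities of Section 3 still hold, since they use only mixing, Lemma 3.1(i) and $\sum\rho_i=1$.

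For $\alpha'$ near $\alpha$ and any unitary character $\psi$, the elements $b$ of Lemma 4.1 form a bounded family in $\Psi^0$. Their symbols decay rapidly, uniformly, outside a fixed closed cone in $\bigcap_{i\in I}U_i$. The operators $L_i$ built from the perturbed spaces $\mathfrak g_i'$ of Lemma 5.1 are uniformly elliptic on this cone.

Thus, given any $\delta>0$, after shrinking the neighbourhood, Lemma 4.2 holds uniformly with $e^{\delta|a|}$ in place of $\langle a\rangle^\kappa$.

Take an even $m>\max(s+\epsilon,m_0)$. The tail bound (11) is unchanged, and $C_1$ does not depend on $\delta$. By (5), the other terms of (10) contribute at most
$$C_\delta(1+j)^n\big(2^{-j}e^{\delta C_1j}\big)^{s+\epsilon}\|\omega\|_{s+\epsilon}.$$
Choose $\delta$ with $\delta C_1(s+\epsilon)<\epsilon\log2$, and apply Lemma 2.1(b). ∎

### Proof of Corollary C

In case (a), the restriction of $L^2_0(X)$ to each simple factor of $S$ is isolated from the trivial representation. This is the strong spectral gap theorem; see [W1, Theorem 6.6, Corollary 6.7, Remark 6.8] and [KeS]. The proof of Theorem B then gives (2).

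In case (c), take $G=\mathbb Z^\ell\ltimes\mathcal N$, where $\mathcal N$ is the nilpotent group. Gorodnik and Spatzier [GS] proved that correlations of Hölder functions decay exponentially in $|a|$ along any $\mathbb Z^r$ whose nonzero elements are ergodic automorphisms. By Sobolev embedding, this gives (2).

Suppose $X$ is compact. Sobolev embedding bounds $\|\phi F\|_\infty$ by finitely many norms $\|(Y_1\cdots Y_h\phi)F\|_{L^2}$. So (EM$_r$) on $L^2_0(X)$ implies (EM$_r$), with a larger $m_0$, on continuous functions of mean zero.

For case (b), compose $H$ with averaging over the compact subgroup. This averaging commutes with $\mathbf d$ and is bounded on every $E^{s,\beta}$.

Finally, the constant functions split off equivariantly and contribute $H^n(A,W)$. ∎

## 6. One logarithm is necessary

We prove Theorem D. The idea is that a wave packet of frequency $N$ in a neutral direction keeps that frequency for a time comparable to $\log N$.

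Write $ax$ for $\alpha(a)x$, and put $D=\dim G$. Give $X$ the metric induced by a right-invariant metric on $G$. Here (2) holds on all of $A$.

**Step 1: a slowly recurrent point.** Fix a compact set $\Omega\subset X$ of positive measure. For small $\epsilon$, cover it by $O(\epsilon^{-D})$ balls of radius $\epsilon$. For each ball choose a nonnegative bump function equal to 1 on the doubled ball, with integral $O(\epsilon^D)$ and $E_{m_0}$ norm $O(\epsilon^{-m_0})$. Applying (2) to these functions minus their means gives
$$\operatorname{vol}\{x\in\Omega:\operatorname{dist}(ax,x)<\epsilon\}\le C\epsilon^D+C\epsilon^{-D-2m_0}e^{-\gamma|a|}.$$
With $\epsilon=e^{-\delta|a|}$ and $\delta$ small, this is summable over $a$. Each $a\ne0$ is mixing, so its fixed set is null. By Borel–Cantelli, there are $x\in X$ and $c_0>0$ with
$$\operatorname{dist}(ax,x)\ge c_0e^{-\delta|a|}\qquad(a\neq0).\tag{13}$$

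**Step 2: a wave packet.** The hyperbolic part of $\operatorname{Ad}\alpha(e_1)$ on $\mathfrak s$ is $e^{\operatorname{ad}Y_0}$ with $Y_0\ne0$. By uniqueness of the Jordan decomposition, $A$ fixes $Y_0$. The Killing dual of $Y_0$ pulls back to a nonzero $\xi\in\mathfrak g^*$ fixed by $\operatorname{Ad}^*\alpha(A)$. Choose $Z\in\mathfrak g$ with $\xi(Z)=1$.

For large $N$ and $Y\in\mathfrak g$, put $\widetilde Y=Y-iN\xi(Y)$. Using a fixed bump function $\phi$ on $\mathfrak g$, define a function of $L^2$ norm one by
$$u_0(\exp(y)x)=c_N\,e^{-iN\xi(y)}\phi(N^{1/2}y).$$
In these coordinates, $Y$ acts as $-\partial_Y$ plus a smooth vector field vanishing at $y=0$. Remove the phase and pass to the variable $N^{1/2}y$. Then $\widetilde Y$ becomes $N^{1/2}$ times a first-order operator whose coefficients are bounded in $C^\infty$ on $\operatorname{supp}\phi$. Hence, for unit vectors $Y_1,\dots,Y_h$,
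$$\|\widetilde Y_1\cdots\widetilde Y_hu_0\|\le C_hN^{h/2}.\tag{14}$$
Since $Zu_0=iNu_0+\widetilde Zu_0$, the function $u=Zu_0/\|Zu_0\|$ also satisfies (14). It has mean zero and is supported within $O(N^{-1/2})$ of $x$.

**Step 3: translates of the packet.** Let $R=\lfloor c\log N\rfloor$. Choose $c>0$ so small that, for large $N$ and $0<|a|\le4R$,
$$\|\operatorname{Ad}\alpha(a)\|\le N^{1/8},\qquad\operatorname{dist}(ax,x)\ge N^{-1/4}.$$
This is possible by (13). For such $a$, the function $\tau(a)u$ is supported within $O(N^{-3/8})$ of $ax$, so it is orthogonal to $u$. Thus the vectors $\tau(a)u$ with $|a|\le2R$ are orthonormal.

For $F:A\to\Lambda^\bullet\mathbb C^\ell$ supported in $|a|\le2R$, put $JF=\sum_a\tau(a)u\otimes F(a)$. Then $\|JF\|$ equals the $\ell^2$ norm $\|F\|$.

Because $\xi$ is invariant, $\widetilde Y\tau(a)=\tau(a)\widetilde{Y'}$ with $Y'=\operatorname{Ad}\alpha(-a)Y$. So (14) gives, for $h\ge1$,
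$$\|\widetilde Y_1\cdots\widetilde Y_hJF\|\le C_hN^{5h/8}R^{\ell/2}\|F\|\le C_hN^{3h/4}\|F\|.\tag{15}$$
It follows that $|JF|_m\le CN^m\|F\|$. Therefore $K_m(t,JF)\le C\min(1,tN^m)\|F\|$, and
$$\|JF\|_{s,\beta}\le CN^s(\log N)^\beta\|F\|.\tag{16}$$

Let $\Pi$ be the spectral projection of the self-adjoint operator $-iZ$ onto $[N/2,\infty)$. By (15),
$$\|(1-\Pi)JF\|\le(2/N)^h\|\widetilde Z^hJF\|\le C_hN^{-h/4}\|F\|.$$
Also $\|\Pi\eta\|\le CK_m(N^{-m},\eta)\le CN^{-s}\|\eta\|_s$. Taking $h\ge4s$ gives, for every cochain $\eta$,
$$|\langle\eta,JF\rangle|\le CN^{-s}\|\eta\|_s\|F\|.\tag{17}$$

**Step 4: the lower bound.** The operator $\mathbf d$ is bounded on $L^2$ cochains. For $F$ supported in $|a|\le 2R-1$, the map $J$ intertwines $\mathbf d$ and its adjoint $\mathbf d^*$ with the corresponding difference operators on $\mathbb Z^\ell$.

Fix a nonzero $f\in C_c^\infty(\mathbb R^\ell)$ supported in the unit ball. Put
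$$F(a)=f(a/R)\,e_1\wedge\dots\wedge e_{n-1},\qquad\omega=\mathbf dJF=J\mathbf dF.$$
Since $n-1<\ell$ and $\partial_\ell f\not\equiv0$, Riemann sums give
$$\|\mathbf dF\|\asymp R^{\ell/2-1},\qquad\|\mathbf d^*\mathbf dF\|\le CR^{\ell/2-2}.$$
Let $\eta$ be any primitive of $\omega$ in $E^s$. By (17),
$$\|\mathbf dF\|^2=\langle\mathbf d\eta,\omega\rangle=\langle\eta,J\mathbf d^*\mathbf dF\rangle\le CN^{-s}R^{-1}\|\eta\|_s\|\mathbf dF\|.$$
Together with (16), this gives
$$\|\eta\|_s\ge c\,(\log N)^{1-\beta}\|\omega\|_{s,\beta}.\tag{18}$$

Let $\mathcal Z\subset\mathcal C^n(E^{s,\beta})$ be the closed subspace of cocycles, with the extra condition $\mathcal I=0$ if $n=\ell$. It contains the cochains $\omega$ just constructed.

Suppose every element of $\mathcal Z$ had a primitive in $E^s$. Then the Banach space
$$\{(\eta,\omega)\in\mathcal C^{n-1}(E^s)\times\mathcal Z:\mathbf d\eta=\omega\}$$
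would project onto $\mathcal Z$. By the open mapping theorem, primitives could be chosen with $\|\eta\|_s\le C\|\omega\|_{s,\beta}$. This contradicts (18) as $N\to\infty$. ∎

## References

- **[BGHW]** Y. Guedes Bonthonneau, C. Guillarmou, J. Hilgert, T. Weich, *Ruelle–Taylor resonances of Anosov actions*, J. Eur. Math. Soc.
- **[BT]** R. Bott, L. Tu, *Differential Forms in Algebraic Topology*, Springer, 1982.
- **[GS]** A. Gorodnik, R. Spatzier, *Mixing properties of commuting nilmanifold automorphisms*, Acta Math. 215 (2015). See also *Exponential mixing of nilmanifold automorphisms*, arXiv:1210.2271.
- **[H]** L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.
- **[KK]** A. Katok, S. Katok, *Higher cohomology for abelian groups of toral automorphisms*, I and II, Ergodic Theory Dynam. Systems 15 (1995) and 25 (2005).
- **[KS]** A. Katok, R. Spatzier, *First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity*, Publ. Math. IHÉS 79 (1994).
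- **[KeS]** D. Kelmer, P. Sarnak, *Strong spectral gaps for compact quotients of products of PSL(2,R)*, J. Eur. Math. Soc. 11 (2009).
- **[KM]** D. Kleinbock, G. Margulis, *Bounded orbits of nonquasiunipotent flows on homogeneous spaces*, Amer. Math. Soc. Transl. 171 (1996), Appendix.
- **[R1]** F. A. Ramírez, *Higher cohomology for Anosov actions on certain homogeneous spaces*, J. Anal. Math. 121 (2013), arXiv:1107.4689.
- **[R2]** F. A. Ramírez, *Invariant distributions and cohomology for geodesic flows and higher cohomology of higher-rank Anosov actions*, J. Funct. Anal. 265 (2013), arXiv:1210.0475.
- **[W1]** Z. J. Wang, *Cocycle rigidity of abelian partially hyperbolic actions*, arXiv:1703.05879.
- **[W2]** Z. J. Wang, *The twisted cohomological equation over the partially hyperbolic flow*, arXiv:1809.04672.
- **[W3]** Z. J. Wang, *Local rigidity of higher rank partially hyperbolic algebraic actions*, arXiv:1103.3077 (an earlier version is joint with A. Katok).
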